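\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[a4paper,margin=2.3cm]{geometry}
\usepackage{hyperref}
\newcommand{\mg}{\mathcal{G}}
\newcommand{\mr}{\mathscr{R}}
\newcommand{\md}{\mathcal{D}}
\newcommand{\ml}{\mathcal{L}}
\newcommand{\mn}{\mathcal{N}}
\newcommand{\ma}{\mathcal{A}}
\newcommand{\me}{\mathcal{E}}
\newcommand{\PML}{\mathcal{PML}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\HH}{\mathbb{H}^2}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{ques}[thm]{Question}

\title{Goeritz groups of connected sums of lens spaces in every genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Goeritz group of a genus $g$ Heegaard splitting of a connected sum of two or more lens spaces is finitely generated if and only if $g\le 3$. The reducing sphere complex is connected in genus three and has infinitely many components in every higher genus. The same holds for the $3$-sphere, so the Powell conjecture fails for all $g\ge4$.
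\end{abstract}

\maketitle

\noindent{\bf Keywords}: \emph{Heegaard splitting}, \emph{Goeritz group}, \emph{Reducing sphere complex}, \emph{Powell conjecture}.

\section{Introduction}

A \emph{Heegaard splitting} $N=V\cup_\Sigma W$ cuts a closed orientable 3-manifold $N$ into two handlebodies along a surface $\Sigma$ of genus $g$. Its \emph{Goeritz group} $\mg(N,\Sigma)$ consists of the isotopy classes of orientation-preserving diffeomorphisms of $N$ that carry each of $V$ and $W$ to itself. An essential curve in $\Sigma$ that bounds disks on both sides is a \emph{reducing curve}. These curves span the \emph{reducing sphere complex} $\mr$ inside the curve complex. The following is part of a problem of Minsky \cite{Gor}.

\begin{ques}\label{q}
Is $\mg(N,\Sigma)$ always finitely generated?
\end{ques}

Cho and Koda \cite{CK} showed that the group is finitely presented for all reducible splittings of genus two. For $S^3$, the Powell conjecture \cite{Pow} asserts that an explicit finite set generates it in every genus. Freedman and Scharlemann \cite{FS1} proved this in genus three, Scharlemann \cite{Sch} proved a stable version, and Zupan \cite{Zup} related the conjecture to the connectivity of $\mr$. Chen and Zou \cite{CZ} proved that $\mg(N,\Sigma)$ is finitely generated and $\mr$ is connected when $g=3$ and $N$ is a connected sum of two lens spaces. They also asked whether finite generation passes from two splittings to their connected sum.

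We determine what happens in every genus and for any number of summands.

\begin{thm}\label{main}
Let $N$ be a connected sum of two or more lens spaces, or $S^3$, and let $\Sigma$ be a Heegaard surface of genus $g$. Then $\mg(N,\Sigma)$ is finitely generated if and only if $g\le3$. The complex $\mr$ is connected if $g=3$, and has infinitely many components if $g\ge4$.
\end{thm}

The negative half holds much more generally.

\begin{thm}\label{infinite}
Let $(N,\Sigma)=(N_1,\Sigma_1)\sharp(N_2,\Sigma_2)$, where $\Sigma_i$ has genus $g_i\ge2$ and $g_i>\dim H_1(N_i;\Q)$ for $i=1,2$. If $N$ is reducible or $N=S^3$, then $\mg(N,\Sigma)$ is not finitely generated, and $\mr$ has infinitely many components.
\end{thm}

\begin{cor}\label{cor}
Question \ref{q} has a negative answer, and the Powell conjecture is false, in every genus $g\ge4$. A connected sum of two splittings with finitely presented Goeritz groups need not have a finitely generated Goeritz group.
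\end{cor}

Two earlier statements are incompatible with Theorem \ref{infinite}. The preprint of Iguchi \cite{Igu} announces a proof of the Powell conjecture in all genera. The uniqueness theorem of Freedman and Scharlemann \cite[Theorem 1.6]{FS2} is also contradicted, as long as its eyeglass twists are required to have lenses disjoint from the sphere or disk being moved. We have not located the faulty step in either proof. In Section \ref{compare} we give a second, algebraic counterexample to the statement in \cite{FS2}, which can be checked separately from our main argument. The proof in \cite{CZ} uses \cite{FS2}, so we prove the genus three case of Theorem \ref{main} without it.

For $S^3$ in genus four, Cho, Koda and Lee \cite{CKL2} reduced the connectivity of $\mr$ to a question about two reducing spheres that miss a common non-separating disk. Our examples are of this kind. We find a disk of $V$ near which the weak reducing pairs fall into infinitely many classes. Since the disk complex of $\Sigma$ is $2$-connected, these classes cannot be joined by going around that disk. We do not treat a single lens space, nor finite presentability in genus three.

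Section \ref{pre} collects facts about disks and eyeglass twists, and Section \ref{disk} deals with the disk complex. The local classes are constructed in Section \ref{bar}. Theorem \ref{infinite} is proved in Section \ref{inf}, and Theorem \ref{main} in Section \ref{three}.

\section{Preliminaries}\label{pre}

Lens spaces do not include $S^3$ or $S^2\times S^1$. Curves are simple, closed and essential, and are taken up to isotopy unless a position is specified. Thus a curve is disjoint from itself. We write $\tau_c$ for the Dehn twist about $c$.

A \emph{meridian} of a handlebody or compression body $U$, or a $U$-meridian, is a curve that bounds a disk in $U$. For a handlebody of genus at least two, the meridians span a contractible complex $\md(U)$ \cite{McC}. A curve is \emph{disk-busting} in a handlebody $U$ if it is disjoint from no meridian. This holds exactly when it is not conjugate into a proper free factor of $\pi_1(U)$ \cite{Lyo}.

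Suppose a meridian $c$ crosses a system of disjoint meridians minimally and nontrivially. An outermost subdisk of the disk bounded by $c$ meets $c$ in a \emph{wave}: an arc that misses the system in its interior and has both ends on the same side of one member $b$. \emph{Surgery} along the wave replaces $b$ by two meridians that are disjoint from the system and together meet $c$ fewer times than $b$ does. They miss every curve that misses both $b$ and $c$.

\begin{lem}\label{wave}
Let $b,c$ be curves in minimal position in a closed surface $S$, with $b$ non-separating. Let $\omega$ be a component of $c\setminus b$ with both ends on the same side of $b$. Then $\omega$ and an arc of $b$ form an essential curve in the surface obtained by compressing $S$ along $b$.
\end{lem}

\begin{proof}
Otherwise, in $S$ cut along $b$, the arc $\omega$ cuts off an annulus containing the second copy of $b$. Every arc of $c$ starting on the second copy then ends on the first. Counting $\omega$, the first copy carries more points of $c$ than the second, which is absurd.
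\end{proof}

The next proof is the wave argument of Starr \cite{Sta}.

\begin{lem}\label{open}
Let $\beta$ be disk-busting in a handlebody $U$ of genus at least two. Then every curve in some neighborhood of $\beta$ in $\PML(\partial U)$ is disk-busting.
\end{lem}

\begin{proof}
Choose a cut system of meridians that meets $\beta$ in the fewest points, and cut $\partial U$ along it to get a planar surface $P$. A curve $c$ close to $\beta$ contains a parallel copy of every arc of $\beta\cap P$. Suppose a meridian $m$ misses $c$. If $m$ lies in $P$, it misses $\beta$, a contradiction. Otherwise $m$ has a wave, which can be isotoped in $P$ off $\beta$. Surgery along this wave splits a member of the cut system into two meridians. Both meet $\beta$, so each meets $\beta$ fewer times than that member does. One of them can replace it in the cut system, contradicting minimality.
\end{proof}

\begin{lem}\label{bust}
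Let $U$ be a handlebody of genus at least two, and $c\subset\partial U$ a curve that is nonzero in $H_1(U)$. Either $c$ is disk-busting, or there is a curve $t$ meeting $c$ once such that the boundary of a regular neighborhood of $c\cup t$ is disk-busting.
\end{lem}

\begin{proof}
Suppose $c$ is not disk-busting. Cut $U$ along a maximal system of non-parallel essential disks missing $c$, and let $U_0$ be the piece containing $c$. Then $c$ is disk-busting in $U_0$. It is non-separating in $\partial U_0$, being nonzero in homology. Banding the scars together away from $c$ gives $U=U_0\natural U_1$, with $U_1$ of positive genus. Write $\pi_1(U)=A_0*A_1$ accordingly.

Let $t$ be a band sum of a curve $t_0\subset\partial U_0$ meeting $c$ once and a disk-busting curve $u\subset\partial U_1$. With a suitable base point, $c,t_0\in A_0$, $u\in A_1$ and $t=t_0u$. As $c$ and $t$ do not commute, the one-holed torus around $c\cup t$ is incompressible. A meridian missing its boundary therefore misses $c\cup t$, so that $c$ and $t$ lie in a proper free factor $C$. Now $C\cap A_0$ is a free factor of $A_0$ containing $c$, hence is $A_0$. Then $u\in C$, and likewise $A_1\le C$, a contradiction.
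\end{proof}

If $c$ bounds a disk in the opposite handlebody, then so does the curve obtained in Lemma \ref{bust}, since it is a band sum of two copies of $c$.

A \emph{weak reducing pair} $(u,w)$ consists of a $V$-meridian $u$ and a disjoint $W$-meridian $w$. An \emph{eyeglass} $(u,w,\lambda)$ is such a pair of \emph{lenses} together with an embedded arc $\lambda\subset\Sigma$, the \emph{bridge}, joining them and missing them in its interior. Let $\gamma$ be the third boundary curve of a regular neighborhood of $u\cup\lambda\cup w$. The \emph{eyeglass twist} $\tau_u\tau_w\tau_\gamma^{-1}$ belongs to $\mg(N,\Sigma)$, and its extension is isotopic to the identity of $N$ \cite{FS1,Zup}. We use the following consequence of the lantern relation; see \cite{FS1} and \cite[Section 3]{CZ}.

\begin{lem}\label{compo}
Suppose the $W$-meridians $w,w_1,w_2$ bound a pair of pants whose interior misses $u\cup\lambda$. Then the twist on $(u,w,\lambda)$ is a product of twists on $(u,w_1,\lambda_1)$ and $(u,w_2,\lambda_2)$, where $\lambda_i$ continues $\lambda$ through the pair of pants to $w_i$.
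\end{lem}

\section{The disk complex}\label{disk}

Let $\Gamma$ be the complex whose vertex set is the disjoint union of those of $\md(V)$ and $\md(W)$, and whose simplices are the pairwise disjoint collections. A reducing curve thus gives two adjacent vertices. For $S^3$, the following is contained in \cite{CT}; see also \cite{Igu}. We give a direct proof by the sweep-out method of Bachman \cite{Bac}.

\begin{pro}\label{conn}
If $g\ge3$ and $N$ is reducible or $N=S^3$, then $\Gamma$ is $2$-connected.
\end{pro}

\begin{proof}
If $N$ is reducible, a \emph{level} means a leaf in a product neighborhood of an essential sphere. If $N=S^3$, it means a horizontal plane in $\mathbb R^3$, where $\infty\notin\Sigma$, and all disks and isotopies below avoid $\infty$. Let $\psi\colon S^{n-1}\to\Gamma$ be simplicial, with $n\le3$.

For each vertex $v$ of $S^{n-1}$ choose a disk $D_v$ representing $\psi(v)$, so that adjacent vertices have disks with disjoint boundaries. Choose disjoint small balls $B_v$ in the union of the levels, missing all these disks. There is an ambient isotopy $s_v^t$, $0\le t\le1$, that carries $D_v$ to a level disk in $B_v$ and is stationary near $\partial D_{v'}$ and on $B_{v'}$ for all $v'$ adjacent to $v$. We take these level disks in distinct levels.

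Choose smooth functions $t_v\colon B^n\to[0,1]$, supported in the cone on the open star of $v$ and away from the cone point, so that the interiors $O_v$ of the sets $\{t_v=1\}$ cover $S^{n-1}$. Let $h_z$ be the composition of the maps $s_v^{t_v(z)}$ in a fixed order. For $z\in O_v$, the curve $h_z(\partial D_v)$ is a transverse intersection curve of $h_z(\Sigma)$ with a fixed level. After shrinking $O_v$ slightly, such a curve persists under small perturbations of the family.

We claim that, after such a perturbation, every $h_z(\Sigma)$ meets some transverse level in a curve that is essential in $h_z(\Sigma)$. If $N$ is reducible, any transverse level will do. Otherwise cut and paste along the inessential curves would give an essential sphere in a handlebody.

Let $N=S^3$. By multijet transversality we may assume that the height function on each $h_z(\Sigma)$ has finitely many critical points, and that the Milnor numbers of those on any one level add up to at most $n+1\le4$. Cut $h_z(\Sigma)$ along regular levels separating the critical values. If all the cutting curves are inessential, one piece $Q$ has genus $g$, so $\chi(Q)\le1-2g\le-5$. But $\chi(Q)$ is the sum of the gradient indices of the critical points in $Q$, and each index is bounded in absolute value by the Milnor number. So $\chi(Q)\ge-4$. This contradiction proves the claim.

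An essential intersection curve that is innermost in its level bounds a disk in $h_z(V)$ or $h_z(W)$, after cut and paste along inessential curves. It gives a vertex of $\Gamma$, and it persists for nearby $z$ and nearby levels. So we can complete the sets $O_v$ to a finite open cover of $B^n$, using sets that miss $S^{n-1}$, with one level and one vertex of $\Gamma$ assigned to each set, and with all the levels distinct. Curves in distinct levels are disjoint. Hence a partition of unity defines a map $B^n\to\Gamma$, and its restriction to $S^{n-1}$ is linearly homotopic to $\psi$.
\end{proof}

Let $\Omega$ be the graph of weak reducing pairs, two pairs being adjacent when they share one entry and their other entries are disjoint. A $\Z/2$-valued function $f$ on the vertices of $\Omega$ is the same as a $1$-cochain on $\Gamma$ that vanishes on $\md(V)$ and $\md(W)$.

\begin{cor}\label{coh}
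Under the hypotheses of Proposition \ref{conn}, the graph $\Omega$ is connected. Moreover, every $\Z/2$-valued $2$-cocycle on $\Gamma$ that vanishes on $\md(V)$ and $\md(W)$ is $\delta f$ for such a function $f$.
\end{cor}

\begin{proof}
A locally constant $f$ is a $1$-cocycle, hence the coboundary of a function that is constant on each of $\md(V)$ and $\md(W)$. So $f$ is constant. A $2$-cocycle as stated is the coboundary of a $1$-cochain whose restrictions to $\md(V)$ and $\md(W)$ are cocycles. Since these complexes are contractible, adding a coboundary makes both restrictions zero.
\end{proof}

\section{Eyeglass twists along long bridges}\label{bar}

In this section and the next, $(N,\Sigma)$ is as in Theorem \ref{infinite}. Write $V=V_1\natural V_2$ and $W=W_1\natural W_2$, and let $\mu$ be the reducing curve along which the sum is taken.

Since $g_1>\dim H_1(N_1;\Q)$, some $V_1$-meridian is nonzero in $H_1(W_1)$. By Lemma \ref{bust}, some $V_1$-meridian $\alpha$ is disk-busting in $W_1$. If $\alpha$ separates, apply a high power of $\tau_\alpha$ to a non-separating $V_1$-meridian crossing $\alpha$ and use Lemma \ref{open}. In either case we obtain a non-separating $V_1$-meridian $a$ that is disk-busting in $W_1$. We fix $a$ and place it in $\Sigma\setminus\mu$. We also fix a cut system $b_1,\dots,b_{g_2}$ of $W_2$ with $b_1$ nonzero in $H_1(V_2)$.

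Let $V'$ be $V$ cut along a disk bounded by $a$, and put $H=\partial V'$. We identify $\Sigma\setminus a$ with $H\setminus\{x,x'\}$, where $x,x'$ are the centers of the two scars. For a curve $c\subset\Sigma\setminus a$, let $\bar c$ be its isotopy class in $H$. Let $\mn_r$ be the set of curves within distance $r$ of $\md(V')$ in the curve complex of $H$, and put
\[
\ml=\{W\text{-meridians disjoint from }a\},\qquad \ml_r=\{c\in\ml:\bar c\in\mn_r\}.
\]
Note that $\mu\in\ml_0$. Surgery shows that $\ml$ spans a connected subcomplex of $\md(W)$. The sets $\ml_r$ behave quite differently.

\begin{pro}\label{local}
For every $r\ge1$ there are a function $\kappa$ on $\ml_r$ and a subgroup $\me\le\mg(N,\Sigma)$, generated by two eyeglass twists, such that
\begin{enumerate}
\item $\kappa(c)=\kappa(c')$ whenever $c$ and $c'$ are disjoint;
\item $\me$ fixes $a$ and preserves $\ml_r$, and $\kappa$ takes infinitely many values on the orbit $\me\mu$.
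\end{enumerate}
\end{pro}

Let $B$ be the compression body obtained from $H\times I$ by attaching $2$-handles along $b_1,\dots,b_{g_2}$. Its other boundary component $F$ has genus $g_1-1\ge1$, so $B$ is irreducible and aspherical. Let $\xi,\xi'$ be the vertical arcs in $B$ from $x,x'$ to $F$.

\begin{lem}\label{legal}
Every $c\in\ml$ bounds a disk in $B$ that misses $\xi\cup\xi'$, and $\bar c$ is essential in $H$.
\end{lem}

\begin{proof}
Remove an annulus around $a$ from $\Sigma$, add the disks bounded by the $b_i$, and take a regular neighborhood $C$ in $W$. Then $C$ is the complement in $B$ of a neighborhood of $\xi\cup\xi'$. The frontier of $C$ in $W$ is parallel in $W_1$ to $\partial W_1\setminus a$. It is incompressible because $a$ is disk-busting. By cut and paste, $c$ bounds a disk in $C$. If $c$ also bounded a disk in $H$, the two disks would form a sphere having intersection number $\pm1$ with $\xi$ or $\xi'$. This is impossible, as $\pi_2(B)=0$.
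\end{proof}

Next we choose a curve of $\ml$ far from $\mn_r$, by the method used in \cite{Hem} to produce splittings of large distance. We use the standard facts on measured laminations in \cite{FLP}.

\begin{lem}\label{far}
Given $r$, there are a curve $b\in\ml$ that is non-separating in $H$, a hyperbolic metric on $H$ in which $b$ is geodesic, and a number $\ell$, such that $b$ cuts the geodesic representative of every curve in $\mn_r$ into arcs of length at most $\ell$.
\end{lem}

\begin{proof}
Let $\mathcal T$ be the group of mapping classes of $H$ generated by the twists about curves of $\ml$. If $\mathcal T$ preserved a multicurve, a component $z$ would be disjoint from $\bar c$ for all $c\in\ml$. Choose $i\in\{1,2\}$ with $z\ne\bar b_i$, and a curve $t$ that meets $b_i$ once and crosses $z$ essentially. The boundary of a neighborhood of $b_i\cup t$ lies in $\ml$ and crosses $z$, a contradiction. So $\mathcal T$ is infinite and irreducible, and it contains a pseudo-Anosov element $\varphi$ by Ivanov's theorem \cite{Iva}. Let $\Lambda^+$ and $\Lambda^-$ be its attracting and repelling laminations.

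Lemma \ref{bust}, applied to $b_1$ and $V'$, gives $\beta\in\ml$ with $\bar\beta$ disk-busting in $V'$. By Lemma \ref{open}, an open neighborhood of $\bar\beta$ in $\PML(H)$ contains no $V'$-meridian. After conjugating $\varphi$ by a high power of $\tau_\beta$, we may assume that $\Lambda^+$ lies in this neighborhood. As $\Lambda^+$ is filling and uniquely ergodic, if $c_n\to\Lambda^+$ and $c_n'$ is disjoint from $c_n$, then $c'_n\to\Lambda^+$. It follows by induction on $r$ that $\Lambda^+$ is not in the closure of $\mn_r$.

Fix a metric in which $b_1$ is geodesic. There are a number $\ell$ and a neighborhood $O$ of $\Lambda^-$ such that $b_1$ cuts every closed geodesic in $O$ into arcs of length at most $\ell$. Otherwise some Hausdorff limit of closed geodesics would contain both $\Lambda^-$ and a half-leaf missing $b_1$. But each half-leaf of such a limit accumulates on all of $\Lambda^-$, and $\Lambda^-$ crosses $b_1$.

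By north--south dynamics, $\varphi^{-n}(\mn_r)\subset O$ for large $n$. Represent $\varphi^n$ by a product $\Phi$ of twists about curves of $\ml$. Then $\Phi$ preserves $\ml$. Take $b=\Phi(b_1)$, and push the metric forward by $\Phi$.
\end{proof}

Fix $r$, $b$, $\ell$ and this metric. Let $p\colon\HH\to H$ be the universal cover and $\tilde x$ a lift of $x$. For $c\in\ml$, let $c^*$ be the geodesic representative of $\bar c$. An ambient isotopy taking $c$ to $c^*$ moves $\tilde x$ into a component $R(c)$ of $\HH\setminus p^{-1}(c^*)$. This convex open region records the side of each lift of $c$ on which $\tilde x$ lies. We use three standard properties; compare \cite{KLS}.
\begin{enumerate}
\item[(R1)] If $c$ and $c'$ are disjoint, the closures of $R(c)$ and $R(c')$ intersect.
\item[(R2)] Pushing $x$ around a loop changes $R(c)$ by the corresponding deck transformation.
\item[(R3)] If an ambient isotopy of $H$ with final map $h$ moves $\tilde x$ to a point $y\in R(c)$, then $h(c)$ is isotopic to $c^*$ in $H\setminus p(y)$.
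\end{enumerate}

The closure of $R(b)$ is the universal cover of $H$ cut along $b$. In this cut surface, choose a pair of pants $Y$ with geodesic boundary, two of whose boundary curves are the copies of $b$.

\begin{lem}\label{barrier}
The preimage of $Y$ in the closure of $R(b)$ has a component $Z$ whose interior misses $R(c)$ for every $c\in\ml_r$.
\end{lem}

\begin{proof}
By Lemma \ref{legal}, $b$ bounds a disk $D_b\subset B$ missing $\xi$. Let $B_b$ be $B$ cut along $D_b$. Consider the meridians of $B_b$ that are obtained by pushing off $b$ the union of an arc of $b$ and a geodesic arc in $H\setminus b$ of length at most $\ell$. They fall into finitely many isotopy classes in $H\setminus b$; call this finite set $\mathcal F$. There is also a number $k$ such that each of them, pushed off by a small enough amount, meets $Y$ in at most $k$ arcs.

For $e\in\mathcal F$, let $E\subset B_b$ be a disk bounded by $e$. The first rational homology of each component of $B_b\setminus E$ maps to a proper subspace of $H_1(B_b;\Q)$. When $E$ separates, this is because both sides have boundary of positive genus. Since $\pi_1(H\setminus b,x)\to\pi_1(B_b)$ is onto, we can choose a loop $\gamma$ in $H\setminus b$, based at $x$, whose homology class avoids all these finitely many subspaces. Then $\gamma$ acts hyperbolically on the Bass--Serre tree of each such disk $E$.

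Fix a point $y_0\in\partial Y$ on a copy of $b$, and a path $\rho$ from $x$ to $y_0$ in the cut surface. Consider the path
\[
\sigma_n=\xi^{-1}\gamma^n\rho
\]
in $B_b$, from $F$ to $y_0$. The least number of points in which a path homotopic to $\sigma_n$ rel endpoints meets $E$ is a distance in the tree of $E$, and so tends to infinity with $n$. It depends only on the class $e\in\mathcal F$, because the relevant isotopies of $E$ can be taken to fix $y_0$ and $F$. Fix $n$ so that this number exceeds $k$ for every $e\in\mathcal F$. Let $Z$ be the component of the preimage of $Y$ that contains the endpoint of the lift of $\gamma^n\rho$ starting at $\tilde x$.

Suppose that a point $y$ in the interior of $Z$ lies in $R(c)$, where $c\in\ml_r$. Drag $x$ to $p(y)$ along the projection of a path in $R(b)$ from $\tilde x$ to $y$. Extend this to an isotopy of $B$ supported away from $D_b\cup F$, with final map $h$. By Lemma \ref{legal}, $h(c)$ bounds a disk missing $h(\xi)$. By (R3), so does $c^*$. Thus \emph{both} $c^*$ and $b$ bound disks in the complement of the single arc $h(\xi)$.

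By cut and paste in that complement, we may assume that the disk bounded by $c^*$ meets $D_b$ only in arcs. Take an outermost subdisk of it. Its wave has length at most $\ell$ by Lemma \ref{far}. By Lemma \ref{wave}, the subdisk yields an essential disk $E\subset B_b$ with $\partial E$ in a class of $\mathcal F$. This disk misses $h(\xi)$, and $\partial E$ meets $Y$ in at most $k$ arcs.

Join $p(y)$ to $y_0$ by a path $\rho'\subset Y$ that meets $\partial E$ at most $k$ times. Every loop in $Y$ is null-homotopic in $B_b$, so $h(\xi)^{-1}\rho'$ is homotopic to $\sigma_n$ rel endpoints. This path meets $E$ at most $k$ times, contradicting the choice of $n$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{local}]
The components of $\HH\setminus\operatorname{int}Z$ are closed half-planes. For $c\in\ml_r$, let $\kappa(c)$ be the one that contains the closure of $R(c)$. Then (1) follows from (R1).

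The stabilizer of $Z$ in $\pi_1(H,x)$ is a free group of rank two. It is generated by loops $\gamma_i=\lambda_ib\lambda_i^{-1}$, $i=1,2$, where $\lambda_1,\lambda_2$ are paths from $x$ to the two sides of $b$ in the cut surface. Each $\lambda_i$ is homotopic to an embedded arc: start with any embedded arc to that side of $b$, and push its endpoint $x$ around a suitable loop in $H\setminus b$. We may assume that these arcs miss $x'$. So $(a,b,\lambda_i)$ is an eyeglass in $\Sigma$. Let $T_i$ be its twist, and put $\me=\langle T_1,T_2\rangle$.

The twist $T_i$ fixes $a$. On $(H,x)$ it acts by pushing $x$ around $\gamma_i^{\pm1}$. Hence it fixes every $\bar c$ and preserves $\ml_r$, and (R2) gives $\kappa(T_ic)=\gamma_i^{\pm1}\kappa(c)$. Each of the half-planes has cyclic stabilizer in $\langle\gamma_1,\gamma_2\rangle$, so its orbit is infinite. This proves (2).
\end{proof}

\section{Infinite generation}\label{inf}

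Let $\ma$ be the set of $V$-meridians that are disjoint from $a$ and inessential in $H$. It consists of $a$ and the boundaries of the one-holed tori containing $a$. By Lemma \ref{legal}, no member of $\ma$ is a $W$-meridian.

Let $u\in\ma$. A $W$-meridian $w$ disjoint from $u$ belongs to $\ml$. Indeed, if $w$ lay in the one-holed torus bounded by $u$, then $u$ would be a $W$-meridian. A $V$-meridian $u'\notin\ma$ disjoint from $u$ is also disjoint from $a$, so $\bar u'$ is a $V'$-meridian. Therefore
\begin{equation}\label{one}
u\in\ma,\ u'\notin\ma,\ \{u,u',w\}\text{ a simplex of }\Gamma\quad\Longrightarrow\quad w\in\ml_1 .
\end{equation}
Let $\Omega_r$ be the full subgraph of $\Omega$ on the pairs $(u,w)$ such that $u\notin\ma$ or $w\in\ml_r$.

\begin{pro}\label{global}
Let $r\ge1$, and let $\kappa$ and $\me$ be as in Proposition \ref{local}. If $T,T'\in\me$ and $\kappa(T\mu)\ne\kappa(T'\mu)$, then $(T\mu,T\mu)$ and $(T'\mu,T'\mu)$ lie in different components of $\Omega_r$.
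\end{pro}

\begin{proof}
Define $\varepsilon\colon\ml_r\to\Z/2$ by letting $\varepsilon(c)=1$ exactly when $\kappa(c)=\kappa(T\mu)$. Define a $2$-cochain $\zeta$ on $\Gamma$ as follows. On a triangle with two $V$-vertices $u,u'$, exactly one of which lies in $\ma$, and one $W$-vertex $w$, put $\zeta=\varepsilon(w)$. This makes sense by \eqref{one}. On all other triangles put $\zeta=0$.

We check that $\zeta$ is a cocycle. In a tetrahedron $\{u,u',u'',w\}$ with three $V$-vertices, zero or two of the $V$-edges have exactly one end in $\ma$, and each such edge contributes $\varepsilon(w)$. In a tetrahedron $\{u,u',w,w'\}$ with two $V$-vertices, the total is $0$ or $\varepsilon(w)+\varepsilon(w')$, which vanishes by Proposition \ref{local}(1). On the faces of every other tetrahedron $\zeta$ is zero.

By Corollary \ref{coh}, $\zeta=\delta f$ for a function $f$ on weak reducing pairs. This means that, along edges of $\Omega$,
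\[
f(u,w)=f(u,w'),\qquad f(u,w)+f(u',w)=\zeta(u,u',w).
\]
Hence the function
\[
f'(u,w)=\begin{cases}f(u,w)+\varepsilon(w),&u\in\ma,\\ f(u,w),&u\notin\ma,\end{cases}
\]
is constant on each component of $\Omega_r$. As $\ml$ is connected, $f(a,w)$ has the same value $f_0$ for all $w\in\ml$. For $\nu\in\me\mu$, the pairs $(\nu,\nu)$ and $(a,\nu)$ are adjacent in $\Omega_r$, so $f'(\nu,\nu)=f_0+\varepsilon(\nu)$. These values differ for $\nu=T\mu$ and $\nu=T'\mu$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{infinite}]
An edge $\nu\nu'$ of $\mr$ gives the path $(\nu,\nu),(\nu,\nu'),(\nu',\nu')$ in $\Omega$. It lies in $\Omega_1$, since no reducing curve belongs to $\ma$. By Propositions \ref{local} and \ref{global}, $\mr$ has infinitely many components.

Suppose that $\mg=\mg(N,\Sigma)$ is finitely generated. Since $\Omega$ is connected, we can join $(\mu,\mu)$ to its image under each generator by a path. The $\mg$-translates of these paths form a connected subgraph $\Omega'$. It contains the orbit of $(\mu,\mu)$ and has finitely many orbits of vertices.

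Suppose an element of $\mg$ takes $(u,w)$ to $(u',w')$, where $u,u'\in\ma$. It fixes $a$, because a member of $\ma$ either is $a$ or bounds a one-holed torus whose only non-separating $V$-meridian is $a$. So it induces a mapping class of $H$ that preserves $\md(V')$. Thus $\bar w$ and $\bar w'$ have the same distance from $\md(V')$. Only finitely many such distances occur in $\Omega'$, so $\Omega'\subset\Omega_r$ for some $r\ge1$. The whole orbit of $(\mu,\mu)$ then lies in one component of $\Omega_r$. This contradicts Propositions \ref{local} and \ref{global}.
\end{proof}

\section{Finite generation in genus three}\label{three}

Let $N$ be as in Theorem \ref{main}. By the theorems of Haken \cite{Hak}, Waldhausen \cite{Wal} and Bonahon--Otal \cite{BO}, every splitting of positive genus of $N$, or of a connected summand of $N$, is a sum of genus one splittings. Assume now that $g=3$. We follow the strategy used for $S^3$ in \cite{FS1,CKL1}, and assign a component of $\mr$ to each weak reducing pair.

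Since $H_1(N;\Q)=0$, the meridians of $V$ and of $W$ span complementary subspaces of $H_1(\Sigma;\Q)$. In particular, reducing curves separate. A separating curve $s$ bounds a unique one-holed torus $\Theta_s$. We say that a reducing curve $\nu$ \emph{encloses} the two non-separating meridians in $\Theta_\nu$.

Let $a$ now be any non-separating $V$-meridian. A \emph{$W$-pair for $a$} consists of two disjoint, homologically independent $W$-meridians, both disjoint from $a$. Cutting along $a$ and a $W$-pair gives a six-holed sphere. Every curve in it that cuts off the two copies of $a$ is a reducing curve enclosing $a$, and every reducing curve enclosing $a$ arises this way. So $a$ is enclosed if and only if it has a $W$-pair.

By surgery, any two $W$-pairs for $a$ are joined by a sequence of moves $\{b,b'\}\to\{b,b''\}$ with $b',b''$ disjoint. Also by surgery, if $a$ is enclosed, then every non-separating $W$-meridian disjoint from $a$ belongs to a $W$-pair. All of this holds with $V$ and $W$ exchanged.

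\begin{lem}\label{comp}
The reducing curves enclosing a given meridian $a$ lie in a single component $C(a)$ of $\mr$.
\end{lem}

\begin{proof}
Say $a$ is a $V$-meridian. Let $\nu$ enclose $a$, and let $P$ be the stabilizer of the component of $\mr$ containing $\nu$. Call an eyeglass $(a,b,\lambda)$ \emph{short} if $b$ is non-separating and lies outside $\Theta_\nu$, and $\lambda$ crosses $\nu$ once. We first show that twists on short eyeglasses lie in $P$.

Collapse $\Theta_\nu$ to a point to get a genus two Heegaard surface $S$. Pushing $\Theta_\nu$ around loops in $S$ (the visional bubble moves of \cite{CZ}) and turning it by half twists give elements of $\mg(N,\Sigma)$ that fix $\nu$, and so lie in $P$. They act transitively on the short eyeglasses for which the class of $b$ in $S$, and the side of $b$ reached by $\lambda$, are prescribed. Call that side \emph{good} if the twists lie in $P$.

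Write $S$ as a sum of two genus one splittings, with $W$-meridians $b_1,b_2$. Each side of $b_1$ is reached by a short eyeglass that misses a reducing curve enclosing $b_2$ and disjoint from $\nu$. So both sides of $b_1$ are good, and likewise both sides of $b_2$. A different non-separating meridian $b_3$ disjoint from the cut system $\{b_1,b_2\}$ divides its complement into two pairs of pants. Lemma \ref{compo}, applied to each of them, shows that both sides of $b_3$ are good. All cut systems of a handlebody are connected by such replacements, so every side of every non-separating $W$-meridian of $S$ is good.

Now fix a $W$-pair for $a$. The curves enclosing $a$ in its six-holed sphere correspond to arcs joining the two copies of $a$. Any two such arcs are related by isotopies and by moves across one of the other four holes. Each move changes the current curve $\nu$ by a twist, or its inverse, on an eyeglass that is short for $\nu$. So all these curves lie in one component of $\mr$.

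Finally consider a move $\{b,b'\}\to\{b,b''\}$. The two copies of $a$ lie in the same component of $\Sigma\setminus(a\cup b\cup b'\cup b'')$, since $a$ is not in the span of the $W$-meridians. Hence some curve enclosing $a$ is disjoint from both $W$-pairs.
\end{proof}

\begin{lem}\label{pair}
Let $(a,b)$ be a weak reducing pair of non-separating curves. At least one of $a,b$ is enclosed. If both are, then $C(a)=C(b)$.
\end{lem}

\begin{proof}
Compressing $\Sigma$ along $a$ and $b$ gives a torus, which is compressible since $\pi_1(N)$ is virtually free. By symmetry, assume it compresses into the side $W_b\cup(2\text{-handle along }a)$, where $W_b$ is $W$ cut along the disk bounded by $b$. Jaco's handle addition lemma \cite{Jac} says that adding a $2$-handle to a handlebody along a disk-busting curve yields incompressible boundary. So some meridian of $W_b$ misses $a$. If it separates, replace it by the meridian of the solid torus on the side away from $a$. Together with $b$, it forms a $W$-pair for $a$.

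Suppose both curves are enclosed. As $b$ belongs to a $W$-pair for $a$, some $\nu$ enclosing $a$ misses $b$. Surger a $V$-pair for $b$ along waves of $\nu$ until it misses $\nu$. One of its members $a'$ then lies outside $\Theta_\nu$. In the six-holed sphere obtained by cutting along $a,a',b$, there is a curve disjoint from $\nu$ that cuts off the two copies of $b$. It encloses $b$, so $C(a)=C(b)$.
\end{proof}

\begin{thm}\label{genus3}
If $g=3$, then $\mr$ is connected and $\mg(N,\Sigma)$ is finitely generated.
\end{thm}

\begin{proof}
For a meridian $s$ of one of the handlebodies, let $\hat s=s$ if $s$ is non-separating. Otherwise let $\hat s$ be the non-separating meridian of the same handlebody in $\Theta_s$. For a weak reducing pair $(u,w)$, either $\hat u$ and $\hat w$ are disjoint, or one of $u,w$ is a reducing curve that encloses both. By Lemmas \ref{comp} and \ref{pair}, we may therefore define $C(u,w)$ to be $C(\hat u)$ or $C(\hat w)$, whichever exists.

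Let $(u,w)$ and $(u,w')$ be adjacent in $\Omega$. If $\hat u$ is enclosed, both have the value $C(\hat u)$. Otherwise $\hat u,\hat w,\hat w'$ are pairwise disjoint, and $\hat w,\hat w'$ are homologous up to sign, since $\hat u$ has no $W$-pair. If they were distinct, they would cut $W$ into two solid tori. The one missing $\hat u$ would supply a $W$-pair for $\hat u$. So $\hat w=\hat w'$, and again the values agree. The same holds with $V$ and $W$ exchanged. By Corollary \ref{coh}, $C$ is constant on $\Omega$. Since $C(\nu,\nu)$ is the component containing $\nu$, the complex $\mr$ is connected.

Two distinct disjoint reducing curves divide the splitting into three genus one splittings of $S^3$ or of prime summands of $N$. There are finitely many possibilities up to diffeomorphism, so $\mg(N,\Sigma)$ has finitely many orbits of edges in $\mr$. By \cite[Theorem 1.3]{CZ}, which rests on the Birman exact sequence and not on \cite{FS2}, the stabilizer of a separating reducing curve is finitely generated whenever the Goeritz groups of the two summands are. Here the genus one group is finite, and the genus two group is finitely presented \cite{CK}. Thus $\mg(N,\Sigma)$ acts on a connected graph with finite quotient and finitely generated vertex stabilizers, and so it is finitely generated.
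\end{proof}

\begin{proof}[Proof of Theorem \ref{main} and Corollary \ref{cor}]
The groups for $g\le1$ are finite, the case $g=2$ is in \cite{CK}, and the case $g=3$ is Theorem \ref{genus3}. If $g\ge4$, group the genus one summands into two splittings of genus at least two and apply Theorem \ref{infinite}. Taking $N=S^3$ disproves the Powell conjecture. Taking $g=4$, with two summands of genus two, gives the last assertion of the corollary.
\end{proof}

\section{Uniqueness in Haken's theorem}\label{compare}

Theorem 1.6 of \cite{FS2} states that two isotopic spheres or disks, each aligned with $\Sigma$, are \emph{congruent}. This means that one is carried to the other by isotopies through aligned positions, by moves across trivial genus one summands, and by eyeglass twists whose lenses miss the current sphere or disk.

Suppose the summing sphere in Theorem \ref{infinite} is essential. A move across a trivial summand is an edge of $\mr$. A twist with lenses $u,w$ that takes $\nu$ to $\nu'$ gives the path $(\nu,\nu),(u,\nu),(u,w),(u,\nu'),(\nu',\nu')$, which lies in $\Omega_1$ by \eqref{one}. So Proposition \ref{global} yields isotopic spheres that are not congruent. Here is an example that uses nothing from Sections \ref{disk}--\ref{three}. Neither example conflicts with the weaker statement in which all eyeglass twists are allowed.

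\begin{pro}
There are a Heegaard splitting of a compact $3$-manifold $M$, an aligned disk $E$, and an eyeglass twist $T$ such that $T(E)$ is not congruent to $E$.
\end{pro}

\begin{proof}
Take a genus three splitting of distance at least $3$ \cite{Hem}, with surface $S$. Keep one handlebody $V_0$, and replace the other by the compression body $W_0$ determined by two curves of a cut system. Form $M$ by attaching two $1$-handles to the boundary torus of $V_0\cup W_0$. Enlarge $V_0$ by two tubes that run vertically through $W_0$ and through these handles. This gives $M=V\cup_\Sigma W$, where $W$ is $\partial M\times I$ with two $1$-handles attached. The cocores $E,E'$ of the handles added to $M$ are aligned. They meet $\Sigma$ in curves $\delta,a$ and meet $W$ in vertical annuli.

Write $\pi_1(W)=\pi_1(\partial M)*\langle t_1,t_2\rangle$, with the loops $t_i$ missing $E\cup E'$, and let $K$ be the normal closure of $a$ and $\delta$. Let $d\subset\partial M$ be a loop that crosses $E$ once and misses $E'$. Then
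\[
\pi:=\pi_1(W)/K=A*\langle d\rangle,\qquad A=A_0*\langle t_1,t_2\rangle,
\]
where $A$ and $A_0$ are the images of $\pi_1(W\setminus E)$ and $\pi_1(\partial M\setminus E)$. Attaching $2$-cells to $W$ along $a$ and $\delta$ gives an aspherical space, so $K^{\rm ab}$ is a free $\Z\pi$-module on $a$ and $\delta$. For a diffeomorphism $\phi$ of the splitting that fixes $\partial M$ and acts trivially on $\pi$, let $v(\phi)\in\Z\pi$ be the $a$-coordinate of $\phi(t_2)t_2^{-1}$. The map $v$ is a homomorphism.

Call an element of $\pi$ with normal form $\alpha_0d^{n_1}\alpha_1\cdots d^{n_m}\alpha_m$ \emph{tame} if $A_0$ and the interior syllables $\alpha_1,\dots,\alpha_{m-1}$ generate a proper subgroup of $A$. If $\phi$ preserves $E$, then $v(\phi)$ is supported in $A$, hence on tame elements.

Let $(u,w)$ be a weak reducing pair missing $\delta$. Compress $\Sigma$ along $\delta$, and put $u,w$ in minimal position with $a$. The curve $w$, or a wave of it with respect to the annulus over $a$, gives a $W_0$-meridian in $S$, by Lemma \ref{wave}. If $u$ crossed $a$ or were essential in $S$, it would similarly give a $V_0$-meridian. The two meridians would meet at most once, contradicting the distance assumption. So $u$ lies in the normal closure in $\pi_1(W\setminus E)$ of $a$ and the two copies of $\delta$. In particular there is no trivial summand disjoint from $E$, since its $V$-meridian would cross a disk of $W$ once and so would not lie in $K$.

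A twist with lenses $u,w$ acts on $\pi_1(W)$ by inserting a conjugate of $u^{\pm1}$, taken along the bridge, wherever a loop crosses the disk $D_w$ bounded by $w$. So it acts trivially on $\pi$. The bridge misses $D_w$. Hence $v$ of this twist is supported in $A\,(A_w*\langle d\rangle)\,A$, where $A_w$ is the proper free factor of $A$ carried by the component of $W\setminus(E\cup D_w)$ that meets $\partial M$. These elements are tame. If $T(E)$ is congruent to $E$, then $T$ is isotopic to a product of such twists and a map preserving $E$, so $v(T)$ is supported on tame elements.

Now slide the handle $t_1$ in the complement of $E'$ to replace it by $s=t_1dt_2dt_2$. The disk dual to $t_2$ in the basis $s,t_2$ has boundary $b$ disjoint from $a$. Let $T$ be the twist with lenses $a,b$ and a bridge that runs twice along $s$, chosen so that $v(T)=\pm s^2$. The interior syllables of
\[
s^2=t_1\,d\,t_2\,d\,(t_2t_1)\,d\,t_2\,d\,t_2
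\]
include $t_2$ and $t_2t_1$. So $s^2$ is not tame, and $T(E)$ is not congruent to $E$.
\end{proof}

\end{document}
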